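# Approximate groups of bounded VC-dimension: explicit bounds and the optimal error exponent

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

### Definitions

A subset of a group is *symmetric* if it contains 1 and is closed under inversion. Write $g^y=y^{-1}gy$ and $[g,y]=g^{-1}g^y$. Unsubscripted $O(\cdot)$ constants are absolute and can be computed from the proofs.

We use the definitions of Breuillard, Green and Tao [BGT]. The progression $P_0=P(u_1,\dots,u_r;L_1,\dots,L_r)$, of *rank* $r$, consists of the words in which $u_i^{\pm1}$ occur at most $L_i$ times in total. It is a *nilprogression* of step at most $s$ if the $u_i$ generate a nilpotent group of class at most $s$. It is in *$c$-normal form* if:

- $[u_i^{\pm1},u_j^{\pm1}]\in P\big(u_{j+1},\dots,u_r;\frac{cL_{j+1}}{L_iL_j},\dots,\frac{cL_r}{L_iL_j}\big)$ for $i<j$;
- the products $u_1^{n_1}\cdots u_r^{n_r}$ with $|n_i|\le L_i/c$ are distinct;
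- $|P_0|$ is within a factor $c$ of $\prod(2\lfloor L_i\rfloor+1)$.

A *coset nilprogression* in $G$ is the preimage of a nilprogression in $N_G(H)/H$, where $H$ is a finite subgroup.

### Previous results

Conant and Pillay [CP, Theorem 2.1] proved that a finite set $A$ of bounded VC-dimension with $|A^3|\le k|A|$ is, up to an error $\epsilon|A|$, a union of boundedly many translates of a coset nilprogression. Their bounds are ineffective.

The best subsequent result I know is due to Conant and Terry [CT], who obtained polynomial dependence on $k$ and $1/\epsilon$. Their proof for general groups invokes the structure theorem of [BGT]. The covering bound in that theorem is ineffective, so the dependence on the VC-dimension $d$ is not explicit. An effective version of [BGT] was still posed as a problem in September 2026, even for groups of bounded exponent [JKR, §1].

For finite abelian groups of bounded exponent, Alon, Fox and Zhao [AFZ] obtained a subgroup of index $\epsilon^{-d-o(1)}$. Sisask [S] gave explicit results for general abelian groups.

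### New results

**Theorem A.** Let $d\ge1$ be an integer, $k\ge1$, and $\epsilon,\theta\in(0,1]$. Let $A$ be a finite nonempty subset of a group $G$ with $|AA^{-1}|\le k|A|$, whose right translates have VC-dimension at most $d$. There are a number
$$\Xi\le \exp\exp\big(O(d/\theta)\big)\,(k/\epsilon)^{(1+\theta)d},$$
a coset nilprogression $P\subseteq A^{-1}A$ of rank and step at most $d$ in $(9d)^d$-normal form, and sets $D\subseteq C\subseteq A$, such that:

1. $|P|\ge|A|/\Xi$, $A\subseteq CP$ and $|C|\le k\Xi$.
2. $|A\triangle DP|\le\epsilon|A|$ and $|D|\le\Xi$.
3. For each $\delta>0$, the set $Z_\delta=\{g:\delta|P|\le|gP\cap A|\le(1-\delta)|P|\}$ has size at most $(\epsilon/\delta)|A|$.

If $G$ is abelian, then $P$ is a proper coset progression.

Thus every bound is explicit, and small tripling is not needed. Section 7 shows, for $d\ge2$, that the exponent $d$ of $1/\epsilon$ is optimal. It also shows that the rank, and the exponent of $k$ in $\Xi$, are optimal to within 1.

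**Theorem A′.** Suppose instead that $|A^2|\le k|A|$, and that both the left and the right translates of $A$ have VC-dimension at most $d$. Then the same conclusions hold with $P\subseteq AA^{-1}\cap A^{-1}A$ of rank and step at most $2d$, in $(18d)^{2d}$-normal form, and with $\Xi\le\exp\exp(O(d))(k/\epsilon)^{O(d)}$.

A $d$-NIP set in the sense of [CP] has both VC-dimensions at most $2^d$. Applying Theorem A′ with error $\epsilon^2/3$, and taking $Z=(A\triangle DP)\cup Z_\epsilon$, gives [CP, Theorem 2.1] with explicit bounds and with doubling in place of tripling.

The main ingredient is an explicit form of the Breuillard–Green–Tao theorem. It has no VC hypothesis.

**Theorem B.** Let $K\ge2$, and let $A$ be a finite symmetric subset of a group with $|A^3|\le K|A|$. Then $A$ is covered by $\exp(K^{O(1)})$ left translates of a coset nilprogression $P\subseteq A^{402}$ of rank and step $K^{O(1)}$, in $\exp(K^{O(1)})$-normal form.

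The new features of Theorem B are the explicit covering and normal-form bounds. With ineffective covering bounds, [BGT] obtains a smaller power of $A$ or a smaller rank.

### Sources of ideas

The convolution and escape-norm arguments in §2 descend from Gleason, as used in [BGT]. The main new point there is the volume-increment argument in Step 1, which replaces the Lie model. Section 3 quantifies the compactness behind the Peter–Weyl theorem. Section 4 adapts the short bases of Gromov and Buser–Karcher [BK]. The use of stabilizers, Haussler's lemma and a good scale comes from [AFZ], and was developed in [S, CT].

### Standard facts

Ruzsa's triangle inequality $|X||YZ|\le|YX^{-1}||XZ|$ gives $|AA^{-1}|\le|A^2|^2/|A|$. It also gives $|A^j|\le K^j|A|$ for $A$ as in Theorem B.

If $Q$ is symmetric and $C\subseteq A$ is maximal such that the sets $cQ$ are disjoint, then
$$A\subseteq CQ^2,\qquad |C|\le|AQ|/|Q|.\tag{1}$$
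Considering the element of $YZ$ with the most representations gives
$$|Y^{-1}Y\cap ZZ^{-1}|\ge|Y||Z|/|YZ|.\tag{2}$$

We also use **Haussler's lemma** [H]. Let a family of subsets of a finite set $X$ have VC-dimension at most $d$, and let $0<\delta\le1$. If distinct members differ in more than $\delta|X|$ points, then the family has at most $(30/\delta)^d$ members.

## 2. Constructing charts

A *length* is a function $\ell:G\to[0,\infty)$ with $\ell(1)=0$, $\ell(g^{-1})=\ell(g)$ and $\ell(gh)\le\ell(g)+\ell(h)$. Put $B_\ell(t)=\{g:\ell(g)\le t\}$.

A *chart* is a map $b$ from $G$ to a real normed space with the following properties, where $\|g\|:=\|b(g)\|$ and $U(t):=\{g:\|g\|\le t\}$:

- $\|b(g)-b(h)\|=\|g^{-1}h\|$ for all $g,h$;
- $U(1)$ is finite;
- $\|b(gh)-b(g)-b(h)\|\le\|g\|\|h\|$ for $g,h\in U(1)$.

Then $\|\cdot\|$ is a length, and for $g,h\in U(1)$,
$$\|[g,h]\|=\|b(gh)-b(hg)\|\le2\|g\|\|h\|,\qquad\|b(g)+b(g^{-1})\|\le\|g\|^2.\tag{3}$$
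The *weight* of a word $g_1^{e_1}\cdots g_l^{e_l}$, with $e_i=\pm1$, is $w=\sum\|g_i\|$. If $w\le1$, induction gives
$$\Big\|b(g_1^{e_1}\cdots g_l^{e_l})-\sum e_ib(g_i)\Big\|\le w^2.\tag{4}$$

For functions on $G$, write $(gf)(x)=f(g^{-1}x)$, $\partial_gf=gf-f$ and $(\psi*\eta)(x)=\sum_y\psi(y)\eta(y^{-1}x)$. Note that $\partial_{gh}-\partial_g-\partial_h=\partial_g\partial_h$.

**Lemma 1.** Let $L\ge3$, and let $\ell$ be a length with $|B_\ell(\delta)|\le2^L|B_\ell(\delta/2)|<\infty$. There is a probability measure $\eta$ on $B_\ell(\delta)$ such that, for every finitely supported $\psi$, the function $\phi=\psi*\eta$ satisfies
$$\|\partial_h\phi\|_\infty\le\|\partial_h\psi\|_\infty,\qquad|\partial_g\partial_h\phi(x)|\le\frac{8L}{\delta}\,\ell(g^x)\,\|\partial_h\psi\|_\infty .$$

*Proof.* Put $\lambda=2L/\delta$, $w=e^{-\lambda\ell}1_{B_\ell(\delta)}$ and $f=(e^{-\lambda\ell}-e^{-\lambda\delta})_+$. Since $\sum w\ge e^{-L}|B_\ell(\delta/2)|$,
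$$\textstyle\sum w-\sum f=e^{-2L}|B_\ell(\delta)|\le(2/e)^L\sum w\le\frac12\sum w.$$
Also $|f(zg)-f(z)|\le\lambda\ell(g)(w(z)+w(zg))$. Hence $\eta=f/\sum f$ satisfies $\sum_z|\eta(zg)-\eta(z)|\le4\lambda\ell(g)$. Both claims now follow from $\partial_h\phi=(\partial_h\psi)*\eta$ and $g^{-1}x=x(g^x)^{-1}$. ∎

**Proposition 2.** Let $L\ge10^9$ be an integer and $n=L^{20}$. Let $S,X\subseteq G$ be finite, with $S$ symmetric. Suppose that
$$X^y\subseteq S\ \text{ for all }y\in S^n,\qquad|S^n|\le2^L|X|.$$
Then there is a chart with $X\subseteq U(1/L)$, $U(1)\subseteq S^n$, and $|U(t)|\ge t^L|X|$ for $0<t\le1$.

*Proof.* Lemma 1 applies to $(\ell,\delta)$ whenever $X\subseteq B_\ell(\delta/2)$ and $B_\ell(\delta)\subseteq S^n$. Each application below is of this form.

**Step 1: a length that detects powers.** We construct a length $N$ with $B_N(1)\subseteq S^n$ and $N\le L^{-10}$ on $X$, such that
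$$g,g^2,\dots,g^i\in B_N(1)\ \Longrightarrow\ N(g)\le1/i+L^{-2}.\tag{5}$$

Put $p=L^{17}$, $\Omega=S^p$, $\delta=1/(8L)$ and $c=1-2\delta$. Then $c^{L+1}\ge1/2$. Let $\ell_0(g)=\min(1,|g|_S/p)$, where $|g|_S$ is word length, taken to be infinite outside $\langle S\rangle$.

We define lengths $\ell_j$ for $j\le L+1$ such that $\ell_j\le c^{-j}\ell_0$, and $\ell_j\ge1$ outside $\Omega$. Given $\ell_j$, take $\eta_j$ from Lemma 1 for $(\ell_j,\delta)$, and set
$$\phi_j=c^{-1}(1-\delta-\ell_j)_+*\eta_j,\qquad\ell_{j+1}(g)=\|\partial_g\phi_j\|_\infty.$$
Then $\ell_{j+1}\le c^{-1}\ell_j$. The function $\phi_j$ is supported in $\{\ell_j<1\}\subseteq\Omega$, and $\phi_j(1)\ge1$. Evaluating $\partial_g\phi_j$ at $g$ shows that $\ell_{j+1}(g)\ge1$ for $g\notin\Omega$.

Now define lengths
$$N_j(g)=c^j\max\{\ell_j(g^y):y\in\Omega^{3(L+1-j)}\}.$$
They decrease with $j$, and are at least $1/2$ outside $\Omega$. They are at most $1/p$ on $X$, because $\Omega^{3(L+1)}\subseteq S^n$.

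Put $\rho=L^{-7}$. We claim that for some $j\le L$, and all $g$,
$$N_{j+1}(g)\le\rho\ \Longrightarrow\ N_j(g)\le2(j+1)\rho.\tag{6}$$
Let $F_j=B_{N_j}((j+1)\rho)$, so that $X\subseteq F_j\subseteq\Omega$. If $g$ violates (6), then $F_j$ and $gF_j$ are disjoint subsets of $F_{j+1}$. Failure for every $j$ would give $|\Omega|\ge2^{L+1}|X|$, which is impossible.

Fix $j$ satisfying (6), and set
$$\beta(g)=\big(c^{j+1}\partial_{g^y}\phi_j\big)_{y\in\Omega^{3(L-j)}}.$$
The supremum norm of $\beta(g)$ is $N_{j+1}(g)$. Suppose that $N_{j+1}(g),N_{j+1}(h)\le\rho$. For each $y\in\Omega^{3(L-j)}$ we have $g^y,h^y\in\Omega$, so $\partial_{g^y}\partial_{h^y}\phi_j$ is supported in $\Omega^3$. For $x\in\Omega^3$, both $y$ and $yx$ occur in the maximum defining $N_j$. Lemma 1 and (6) therefore give
$$\|\beta(gh)-\beta(g)-\beta(h)\|\le64L^2c^{-j}N_j(g)N_j(h)\le512L^2(L+1)^2\rho^2\le\rho L^{-2}.$$
Put $N=N_{j+1}/\rho$. Telescoping $\beta(g^i)-i\beta(g)$ proves (5). The other two properties of $N$ follow from those of $N_{j+1}$.

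**Step 2: the escape norm is comparable to a length.** Put $V=B_N(1/12)$ and
$$e(g)=1/\min\{i\ge1:g^i\notin V\},$$
with $e(g)=0$ if there is no such $i$. Then $e\le12N$, and $e(g)<1$ exactly when $g\in V$.

By (5), if $g^i\notin V$ then $g^{ia}\notin B_N(1)$ for some $1\le a\le20$. Since $V^{11}\subseteq B_N(1)$, applying this to $g^x$ gives
$$e(g^x)\le20e(g)\qquad(x\in V^5).\tag{7}$$
If $\phi$ is supported in $B_N(1)$ and $\phi(1)=1$, the same observation gives $1\le\|\partial_{g^{ia}}\phi\|_\infty\le20i\|\partial_g\phi\|_\infty$. Hence
$$e(g)\le20\|\partial_g\phi\|_\infty.\tag{8}$$

For any length $\ell\ge e$, define
$$\psi_\ell(x)=\max_{v\in V}\big(1-\ell(xv^{-1})\big)_+.$$
This function equals 1 on $V$, is supported in $V^2$, and satisfies $\|\partial_g\psi_\ell\|_\infty\le\ell(g)$.

Take $\eta$ from Lemma 1 for $(N,1/12)$, and put $\phi=\psi_\ell*\eta$. Then $0\le\phi\le1=\phi(1)$, and $\phi$ is supported in $V^3$. We claim that the length $\ell'(g)=20\|\partial_g\phi\|_\infty$ satisfies
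$$e\le\ell'\le40L^2e+\ell/2.\tag{9}$$
The lower bound is (8). The upper bound is trivial if $L^2e(g)\ge1$.

Otherwise, let $q\ge1$ be an integer with $qL^2e(g)<1$. For $0\le a<q$, the function $\partial_{g^a}\partial_g\phi$ is supported in $V^4$. For $x\in V^4$, the first $L^2$ powers of $(g^a)^x$ lie in $V^9$, so $N((g^a)^x)\le2L^{-2}$ by (5). Lemma 1 gives $\|\partial_{g^a}\partial_g\phi\|_\infty\le192\ell(g)/L$. From the identity
$$\partial_{g^q}=q\partial_g+\sum_{a<q}\partial_{g^a}\partial_g$$
we obtain $\|\partial_g\phi\|_\infty\le1/q+192\ell(g)/L$. If $e(g)>0$, the largest admissible $q$ has $1/q\le2L^2e(g)$. If $e(g)=0$, let $q\to\infty$. This proves (9).

Start from the length $1_{g\ne1}$, iterate $\ell\mapsto\ell'$, and take the pointwise upper limit. The result is a length $\ell$ with
$$e\le\ell\le80L^2e.$$
In particular, $\ell\le960L^{-8}$ on $X$.

**Step 3: the chart.** For this $\ell$, take a new $\eta$ from Lemma 1 for $(\ell,1/2)$. It is supported in $V$. So $\phi=\psi_\ell*\eta$ is supported in $V^3$, and $\phi(1)=1$.

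For $g,h\in V$, the function $\partial_g\partial_h\phi$ is supported in $V^5$. Lemma 1, (7) and (8) give
$$\|\partial_g\partial_h\phi\|_\infty\le16L\cdot20\cdot(80L^2)^2e(g)e(h)\le L^6\|\partial_g\phi\|_\infty\|\partial_h\phi\|_\infty.$$
Put $b(g)=L^6\partial_g\phi$, with the supremum norm. By (8), $U(1)\subseteq V\subseteq S^n$, so $b$ is a chart. On $X$ we have $\|g\|\le L^6\ell(g)\le1/L$.

**Step 4: small balls.** Let $t\le1/L$ and $q=\lfloor1/(10t)\rfloor$, so that $0.09\le qt\le0.1$. Let $F\subseteq U(t)$ be maximal such that $\|g^{-1}h\|>t/2$ for distinct $g,h\in F$. For such $g,h$, (4) gives
$$\|b(g^q)-b(h^q)\|\ge qt/2-2(qt)^2>2/L.$$
So the sets $g^qU(1/L)$, for $g\in F$, are disjoint subsets of $U(1)$, and $|F|\le2^L$. Since $U(t)\subseteq FU(t/2)$, we get $|U(t)|\le2^L|U(t/2)|$. Iterating from $t=1/L$ gives $|U(t)|\ge t^L|X|$. ∎

## 3. Sets of small tripling have charts

**Proposition 3.** Let $A,K$ be as in Theorem B, and put $L=\lceil K^{5000}\rceil$. There is a chart with $U(1)\subseteq A^{402}$ and $|U(t)|\ge(t/2)^L|A|$ for $0<t\le1$.

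*Proof.* On real $\ell^2(G)$, the operator $Tf=f*1_A/|A|$ is a self-adjoint contraction that commutes with left translations. Put $f_0=|A|^{-1/2}1_A$ and $\phi=T^{200}f_0$. Then $\phi$ is supported in $A^{201}$ and has sum $|A|^{1/2}$. Hence $K^{-101}\le\|\phi\|_2\le1$.

Let $T_0$ be the compression of $T$ to $\ell^2(A^{604})$. Its squared Hilbert–Schmidt norm is at most $|A^{604}|/|A|\le L^{1/8}$. Let $W$ be the span of its eigenvectors with eigenvalue at least $L^{-1/8}$ in absolute value. Then $\dim W\le L^{3/8}$. Let $\Pi$ be the orthogonal projection onto $W$.

For $z\in A^{403}$ we have $z\phi=T_0^{200}(zf_0)$, since all the intermediate functions are supported in $A^{604}$. So $\|z\phi-\Pi z\phi\|_2\le L^{-25}$. Taking $z=gy$ and $z=y$ gives
$$\|gy\phi-\Pi g\Pi\,y\phi\|_2\le2L^{-25}\qquad(g\in A,\ y\in A^{402}).$$

The operator-norm unit ball of $\operatorname{End}(W)$ is covered by at most $(3L^{25})^{L^{3/4}}$ balls of radius $L^{-25}$. Choose $A'\subseteq A$ of size at least $(3L^{25})^{-L^{3/4}}|A|$ such that the operators $\Pi g\Pi$, for $g\in A'$, lie in one of these balls. Then
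$$\|gy\phi-hy\phi\|_2\le6L^{-25}\qquad(g,h\in A',\ y\in A^{402}).\tag{10}$$

Put $X=A'^{-1}A'$, $S=\{g:\|g\phi-\phi\|_2\le6L^{-25}\}$ and $n=L^{20}$. For $g\in S^n$ we have $\|g\phi-\phi\|_2\le6L^{-5}<\|\phi\|_2$, so the supports of $g\phi$ and $\phi$ meet. Thus $S^n\subseteq A^{402}$. By (10), $X^y\subseteq S$ for all $y\in S^n$. Finally,
$$|A^{402}|\le K^{402}(3L^{25})^{L^{3/4}}|X|\le2^L|X|.$$
Apply Proposition 2. ∎

## 4. From charts to progressions

Call a coset nilprogression $P$, with finite subgroup $H$, *$R$-good* if:

- it has rank and step at most $R$, and is in $(9R)^R$-normal form;
- its ordered products with $|n_i|\le L_i$ are distinct modulo $H$;
- there is a symmetric set $Q$ with $Q^2\subseteq P$ and $|P^2|\le(18R)^R|Q|$.

In an abelian group, the second condition says that $P$ is proper.

**Proposition 4.** For every chart and every integer $R\ge1$, there are an $R$-good $P\subseteq U(1)$, with $H=U(0)$, and a number $t\in(0,1]$ such that
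$$|P|\ge e^{-O(R^3)}\,t^{-R}\,|U(t)|.$$

*Proof.* By (3), the finite subgroup $H=U(0)$ is normal in $\langle U(1)\rangle$. The map $b$ is constant on its cosets. Passing to $\langle U(1)\rangle/H$, we may assume $H=\{1\}$. Put $\Delta=100^{R^2+1}$.

**Choosing generators.** Suppose that $u_1,\dots,u_j$ have been chosen, where $j\ge0$. Let $W_j$ be the set of elements given by words in $u_1^{\pm1},\dots,u_j^{\pm1}$ of weight at most $\Delta^{-3}$. Define
$$q_j(v)=\operatorname{dist}\big(v,\operatorname{span}(b(u_1),\dots,b(u_j))\big),\qquad\nu_j(v)=q_j(v)+\|v\|/\Delta.$$
Thus $\nu_j$ is a norm with $\|v\|/\Delta\le\nu_j(v)\le2\|v\|$.

Stop if $j=R$, or if no $g\notin W_j$ has $\nu_j(b(g))\le\Delta^{-7}$. Otherwise choose $u_{j+1}\notin W_j$ minimizing $\nu_j(b(u_{j+1}))$. The minimum exists because $U(1)$ is finite, and $\|u_{j+1}\|\le\Delta^{-6}$.

Let $r$ be the number of generators chosen. Put $h_j=q_{j-1}(b(u_j))$ and $s_j=\sum_{i\le j}\|u_i\|$. By minimality,
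$$2\|g\|<h_j+\|u_j\|/\Delta\ \Longrightarrow\ g\in W_{j-1}.\tag{11}$$

Call $u_j^{n_j}\cdots u_1^{n_1}$ an *ordered word*. We prove the following by induction on $j$.

- **(a$_j$)** $s_i\le10^ih_i$ for all $i\le j$.
- **(b$_j$)** Every word $g$ in $u_1^{\pm1},\dots,u_j^{\pm1}$ of weight $w\le\Delta^{-3}$ equals an ordered word of weight at most $\min(2w,2\Delta\|g\|)$.

The statements (b$_0$) and (a$_1$) are immediate.

**Proof of (b$_j$) from (a$_j$) and the earlier cases.** Let $v=\sum_{i\le j}t_ib(u_i)$ with $t_i$ real. Then $|t_j|\|u_j\|\le10^j|t_j|h_j\le10^j\|v\|$. Remove the last term and repeat. This gives
$$\sum_{i\le j}|t_i|\|u_i\|\le\prod_{i\le j}(1+10^i)\,\|v\|\le\Delta\|v\|.\tag{12}$$
For $i<l\le j$, (3) and (11) show that $[u_i^{\pm1},u_l^{\pm1}]\in W_{i-1}$. By (b$_{i-1}$),
$$[u_i^{\pm1},u_l^{\pm1}]\text{ is a word in }u_1^{\pm1},\dots,u_{i-1}^{\pm1}\text{ of weight at most }4\Delta\|u_i\|\|u_l\|.\tag{13}$$

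Given a word of weight $w\le\Delta^{-3}$, move its letters $u_j^{\pm1}$ to the front, leftmost first, using $xu=ux[x,u]$. By (13), moving one such letter creates no new letters $u_j^{\pm1}$, and multiplies the weight of the other letters by at most $1+4\Delta\|u_j\|$. So this round multiplies the total weight by at most $e^{4\Delta w}$.

Repeat for $u_{j-1},\dots,u_1$. Since $e^{8R\Delta w}\le2$, the weight stays at most $2w$ throughout. If the resulting ordered word has weight $w'$, then (4) and (12) give $\|g\|\ge w'/\Delta-w'^2\ge w'/(2\Delta)$. This proves (b$_j$).

**Proof of (a$_{j+1}$), for $1\le j<r$.** Write $u=u_{j+1}$ and $h=h_{j+1}$. Choose real $t_i$ with $\|b(u)+\sum_{i\le j}t_ib(u_i)\|=h$. Let $n_i$ be a nearest integer to $t_i$, so that $|n_i|\le2|t_i|$. Since $h\le\|u\|$, (12) shows that $x=u_j^{n_j}\cdots u_1^{n_1}$ has weight at most $4\Delta\|u\|$.

Put $g=ux$, so that $\|g\|\le5\Delta^{-5}$. If $g$ were in $W_j$, then (b$_j$) would express $u=gx^{-1}$ as a word of weight at most $10\Delta^{-4}+4\Delta^{-5}\le\Delta^{-3}$ in the first $j$ generators. Hence $g\notin W_j$.

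The vector $v=b(u)+\sum n_ib(u_i)$ satisfies
$$\|v\|\le h+s_j/2,\qquad q_j(v)=h,\qquad q_{j-1}(v)\le h+h_j/2.$$
By (4), $\|b(g)-v\|\le25\Delta^2\|u\|^2\le\|u\|/(4\Delta)$. The minimality of $u$ gives
$$h+\|u\|/\Delta\le\nu_j(b(g))\le h+\|v\|/\Delta+\|u\|/(2\Delta).$$
Thus $\|u\|\le2\|v\|\le2h+s_j$. Since also $g\notin W_{j-1}$, the minimality of $u_j$ gives
$$h_j\le\nu_{j-1}(b(g))\le h+h_j/2+(2h+s_j)/\Delta\le\tfrac32h+\tfrac58h_j.$$
So $h_j\le4h$, and $s_{j+1}\le2s_j+2h\le(8\cdot10^j+2)h\le10^{j+1}h$. This completes the induction.

**The progression.** Put $L_i=\Delta^{-4}/\|u_i\|\ge\Delta^2$, and let $P=P(u_r,\dots,u_1;L_r,\dots,L_1)$. Its words have weight at most $w:=R\Delta^{-4}$, so $P\subseteq U(1)$.

By (13), the subgroups $\langle u_1,\dots,u_i\rangle$ form a central series. Moreover, $u_a^{\pm1}$ occurs at most $4\Delta^{-3}L_a/(L_iL_l)$ times in the word in (13). This gives the step bound and the commutator condition.

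To prove distinctness, pass between two ordered words with exponents $|n_i|,|n_i'|\le L_i$ by $\sum|n_i-n_i'|$ unit changes of exponent. Each change has the form $xy\mapsto xuy=xy\,u^y$, where $u=u_i^{\pm1}$ and the word $xy$ has weight at most $w$. By (3) and the chart inequality, it changes $b$ by $\pm b(u_i)$, with error at most $5w\|u_i\|$. By (12), the total change has norm at least
$$(1/\Delta-5w)\sum|n_i-n_i'|\|u_i\|.$$
This is positive unless all the exponents agree.

By (b$_r$), every element of $P^2$ is an ordered word with $|n_i|\le4RL_i$. Hence
$$\prod(2\lfloor L_i\rfloor+1)\le|P|\le|P^2|\le\prod9RL_i.$$
The progression $Q$ with side lengths $L_i/2$ has $Q^2\subseteq P$ and $|Q|\ge\prod(L_i/2)$. So $P$ is $R$-good.

**Its size.** If $r<R$, take $t=\Delta^{-7}/2$. The stopping rule and (b$_r$) give $U(t)\subseteq P$, and $t^{-R}=e^{O(R^3)}$.

If $r=R$, take $t=h_R/3$. By (11) and (b$_R$), every element of $U(t)$ is an ordered word of weight at most $2\Delta t$. By (a$_R$), $\|u_i\|\le\Delta t$ for all $i$. Therefore
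$$|U(t)|\le\prod_{i\le R}\frac{5\Delta t}{\|u_i\|}\le(5\Delta^5t)^R|P|.\qquad∎$$

**Proof of Theorem B.** Apply Proposition 3, and then Proposition 4 with $R=L$. This gives an $L$-good $P\subseteq A^{402}$ with $|P|\ge e^{-O(L^3)}|A|$. Since $|AQ|\le K^{403}|A|$, the covering bound follows from (1). ∎

If $G$ has exponent $m\ge2$, distinctness forces $2\lfloor L_i\rfloor+1\le m$. Then $H\subseteq A^{402}$ is a subgroup of size at least $m^{-K^{O(1)}}|A|$. This is an effective bounded-exponent theorem of the kind asked for in [JKR].

## 5. Charts adapted to a given length

To obtain rank $d$, we need a chart whose small balls are as large as those of a given length. In this section $N$ is a length and $B(t)=B_N(t)$.

**Proposition 5.** There is an absolute constant $\kappa_0$ with the following property. Let $\kappa\ge\kappa_0$, $K=3^\kappa$ and $T=2^K$. Suppose that $|B(t)|\le t^\kappa|B(1)|<\infty$ for $1\le t\le T$. Then there are $E=\exp(K^{O(1)})$ and a chart, with balls $U^*(t)$, such that
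$$U^*(1)\subseteq B(T),\qquad|U^*(t)|\ge|B(t/E)|/E\quad(0<t\le1).$$

*Proof.* The set $A=B(1)$ has $|A^3|\le K|A|$. Take $L$, the chart $b$, and $P\subseteq U(1)\subseteq B(402)$ from the proof of Theorem B. Put $\Gamma=\langle P\rangle$ and $U_\Gamma(t)=U(t)\cap\Gamma$. The group $\Gamma/U(0)$ is nilpotent of class at most $L$. Applying (2) to $P$ and $U(t/2)$ gives
$$|U_\Gamma(t)|\ge t^L|B(T)|/E_1\quad(0<t\le1),\qquad E_1=\exp(K^{O(1)}).\tag{14}$$

**Step 1: conjugation along paths.** For $0<s\le1$, let $\mathcal R(s)$ be the set of endpoints of paths $1=x_0,\dots,x_l$ in $B(T/2)$ with every $x_{i-1}^{-1}x_i\in U_\Gamma(s)$. On a shortest path, the sets $x_{2i}U_\Gamma(s/2)$ are disjoint subsets of $B(T)$. By (14), such a path has length at most $l(s):=2E_1(2/s)^L$.

Put $M=(l(1/2)+1)^L$. We claim that
$$\|z^y\|\le M\|z\|\qquad\big(z\in U_\Gamma(1),\ y\in\mathcal R(1/2)\cup\mathcal R(1/2)^{-1}\big).\tag{15}$$
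Write $y=y_1\cdots y_l$ with $y_i\in U_\Gamma(1/2)$ and $l\le l(1/2)$. Repeated use of $w^g=w[w,g]$ expresses $z^y$ as a product of left-normed commutators $[z,y_{i_1},\dots,y_{i_j}]$, one for each subset of $\{1,\dots,l\}$. Each has norm at most $\|z\|$ by (3), and those with $j\ge L$ have norm zero. This proves (15).

**Step 2: elements of small $N$-length nearly commute.** Put $\sigma=1/(25M^3)$. We claim that
$$\|[z,g]\|\le(25M^2)^LN(g)\|z\|\qquad(z,g\in U_\Gamma(\sigma)).\tag{16}$$
Let $z_0=z$, $z_{j+1}=[z_j,g]$ and $a_j=\|z_j\|$. Then $\sigma\ge a_0\ge a_1\ge\dots\ge a_L=0$. We have the identity
$$z_j^{-1}z_j^{g^i}=z_{j+1}z_{j+1}^g\cdots z_{j+1}^{g^{i-1}}.$$

Suppose that $iN(g)\le1$. Then $g^m\in\mathcal R(\sigma)$ for $0\le m\le i$, so (15) applies to these powers. The identity with $j+1$ in place of $j$ gives $\|b(z_{j+1}^{g^m})-b(z_{j+1})\|\le mMa_{j+2}$. If also $iMa_{j+1}\le1$, applying (4) to the identity gives
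$$ia_{j+1}\le2Ma_j+(iMa_{j+1})^2+i^2Ma_{j+2}.$$

Now suppose that $\alpha_j:=a_{j+1}/a_j>5MN(g)$. Take $i=\lceil4M/\alpha_j\rceil\le5M/\alpha_j$. Both conditions on $i$ hold. Moreover, $ia_{j+1}\ge4Ma_j$ and $(iMa_{j+1})^2\le25M^4a_j^2\le Ma_j$. Thus $a_{j+2}\ge a_j/i^2$, which gives
$$\alpha_{j+1}\ge\alpha_j/(25M^2).$$
If (16) failed, induction would give $\alpha_j>(25M^2)^{L-j}N(g)\ge0$ for every $j<L$. This contradicts $a_L=0$.

**Step 3: a second chart.** Put $E_2=l(\sigma)M^2(25M^2)^L/\sigma=\exp(K^{O(1)})$. Let $g\in U_\Gamma(\sigma)$, and let $y\in\mathcal R(\sigma)$ have shortest path $x_0,\dots,x_l$. With $z=x_m^{-1}x_{m-1}$ we have
$$x_mgx_m^{-1}=(x_{m-1}gx_{m-1}^{-1})\,(x_{m-1}[g,z]x_{m-1}^{-1}).$$
By (15) and (16), $ygy^{-1}=gw$ for some $w\in\Gamma$ with $\|w\|\le\sigma E_2N(g)/M$. If $i\ge1$ and $iN(g)\le1/E_2$, another application of (15) gives
$$yg^iy^{-1}=g^iw^{g^{i-1}}\cdots w^gw\in g^iU_\Gamma(\sigma).\tag{17}$$

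Define the finite symmetric sets
$$X_1=\{g^i:g\in U_\Gamma(\sigma),\ i\ge1,\ iN(g)\le1/E_2\},$$
$$X=X_1\cup U_\Gamma(\sigma/M),\qquad S=U_\Gamma(\sigma)X_1U_\Gamma(\sigma).$$
By (14), $|B(T)|\le2^{L'}|X|$ for an integer $L'$ with $10^9\le L'\le K^{O(1)}$. Put $n=L'^{20}$. If $\kappa_0$ is large enough, then $805n\le T/2$.

Each element of $S$ is a product of elements of $U_\Gamma(\sigma)$ whose $N$-lengths sum to at most $805$. So $S^n\subseteq\mathcal R(\sigma)\subseteq B(T)$. By (15), (17) and the symmetry of $S^n$, we have $X^y\subseteq S$ for all $y\in S^n$. Proposition 2 now gives a chart, with length $\|\cdot\|_*$, such that $X\subseteq U^*(1/2)$ and $U^*(1)\subseteq B(T)$.

Finally, let $0<t\le1$, $q=\lceil1/t\rceil$ and $g\in U_\Gamma(\sigma)\cap B(t/(2E_2))$. Then $g,\dots,g^q\in X$. Telescoping the chart inequality gives $q\|g\|_*\le\frac12+\frac q2\|g\|_*$, so $g\in U^*(t)$. By (2) and (14),
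$$|U^*(t)|\ge\frac{|U_\Gamma(\sigma/2)|\,|B(t/(4E_2))|}{|B(T)|}\ge\frac{(\sigma/2)^L}{E_1}\,|B(t/(4E_2))|.\qquad∎$$

**Theorem 6.** Let $d\ge1$ be an integer, $Y>0$ and $\theta\in(0,1]$. Suppose that $|B(t)|\ge t^dY$ for $0<t\le1$, and that $|B(1)|\le\Lambda Y$. Then $B(1)$ contains a $d$-good $P$ with
$$|P|\ge Y\Lambda^{-\theta}\big/\exp\exp(O(d/\theta)).$$

*Proof.* Take $\kappa=\max(\kappa_0,2d/\theta)$, with $K,T$ as above, and put $t_0=(\Lambda T^\kappa)^{-1/(\kappa-d)}$. Choose $t_1\in[t_0,1]$ maximizing $|B(t)|t^{-\kappa}$. The maximum exists because $|B(t)|$ is a nondecreasing right-continuous step function. We have
$$\Lambda Yt_1^{-\kappa}\ge|B(t_1)|t_1^{-\kappa}\ge Yt_0^{d-\kappa}=\Lambda YT^\kappa,$$
so $t_1T\le1$. By maximality, Proposition 5 applies to the length $N/t_1$. It gives a chart with
$$U^*(1)\subseteq B(1),\qquad|U^*(t)|\ge E^{-d-1}t_0^d\,t^d\,Y.$$
Proposition 4 with $R=d$ gives $|P|\ge e^{-O(d^3)}E^{-d-1}t_0^dY$. Since $d/(\kappa-d)\le\theta$, we have $t_0^d\ge(\Lambda T^\kappa)^{-\theta}$. The result follows because $K=\exp(O(d/\theta))$. ∎

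## 6. Proofs of Theorems A and A′

**Proof of Theorem A.** Consider the length $N_A(g)=|Ag\triangle A|/|A|$. Since $\sum_g|Ag\cap A|=|A|^2$, we have $|B_{N_A}(1)|\le2|A|$.

For $0<t\le1$, choose a maximal $F\subseteq A$ such that the sets $Af^{-1}$, for $f\in F$, pairwise differ in more than $t|A|$ points. These sets lie in $AA^{-1}$, so Haussler's lemma gives $|F|\le(30k/t)^d$. By maximality, $A\subseteq FB_{N_A}(t)$. Hence
$$|B_{N_A}(t)|\ge\big(t/(30k)\big)^d|A|.$$

Put $J=(18d)^d$ and $\epsilon'=\epsilon/(2J^2)$. Apply Theorem 6 to $N_A/\epsilon'$, with $Y=(\epsilon'/(30k))^d|A|$ and $\Lambda=2(30k/\epsilon')^d$. We obtain a $d$-good $P$ on which $N_A\le\epsilon'$. In particular, $P\subseteq A^{-1}A$. The number $\Xi=2J|A|/|P|$ satisfies the stated bound.

Let $Q$ be as in the definition of goodness, so that $|P^2|\le J|Q|$. Take $C$ as in (1).

*Conclusion 1.* Let $a\in A$ and $p\in P$. At least $|A|/2$ elements $a'\in A$ satisfy $a'p\in A$. Each gives a representation $ap=(aa'^{-1})(a'p)$ with factors in $AA^{-1}$ and $A$. So $|AP|\le2k|A|$. By (1), $A\subseteq CP$ and $|C|\le2k|A|/|Q|\le k\Xi$.

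*Conclusion 2.* Put $m(g)=\min(|gP\cap A|,|gP\setminus A|)$ and $D=\{c\in C:|cP\cap A|\ge|P|/2\}$. Since $A\subseteq CP$,
$$|A\triangle DP|\le\sum_{c\in C}m(c)\le\frac2{|P|}\sum_{c\in C}|cP\cap A|\,|cP\setminus A|.$$
Each point $x$ lies in at most $J$ of the sets $cP$, because the corresponding sets $cQ$ are disjoint subsets of $xP^2$. So the last sum counts pairs $(x,xg)$ with $x\in A$, $g\in P^2$ and $xg\notin A$, each at most $J$ times. For $g\in P^2$ we have $|Ag\setminus A|\le\epsilon'|A|$. Therefore
$$|A\triangle DP|\le2J\epsilon'|A||P^2|/|P|\le\epsilon|A|.$$
The same overlap bound gives $|D||P|/2\le J|A|$, so $|D|\le\Xi$.

*Conclusion 3.* We have $m(g)\le\sum_{p\in P}|1_A(gp)-1_A(g)|$. Summing over $g$ gives $\delta|P||Z_\delta|\le\epsilon'|A||P|$. ∎

**Proof of Theorem A′.** Use the length $N(g)=\max(|Ag\triangle A|,|gA\triangle A|)/|A|$. Apply Haussler's lemma, with separation $t|A|/2$, to the families $\{aA:a\in A\}$ and $\{Aa:a\in A\}$ on $A^2$. By pigeonholing, there are $A_1,A_2\subseteq A$, each of size at least $(t/(60k))^d|A|$, such that
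$$|gA\triangle A|\le t|A|\quad(g\in A_1^{-1}A_1),\qquad|Ag\triangle A|\le t|A|\quad(g\in A_2A_2^{-1}).$$
By (2), $|B_N(t)|\ge(t/(60k))^{2d}|A|/k$.

Now repeat the preceding proof with this length, with $2d$ in place of $d$, and with $\theta=1$. Since $N\le1$ on $P$, we get $P\subseteq AA^{-1}\cap A^{-1}A$. In conclusion 1, use $|AA^{-1}|\le k^2|A|$ and absorb the extra factor $k$ into $\Xi$. ∎

## 7. Sharpness

Fix $d\ge2$.

**Proposition 7.** Let $j\le q$ be powers of 3. There is a set $A$ satisfying the hypotheses of Theorem A with $k=(d+1)^2j$, and there is $\epsilon\asymp_dj/q$, with the following property. Whenever $P$ is a coset nilprogression of any rank and $|A\triangle DP|\le\epsilon|A|$, both $|D|$ and $|A|/|P|$ are $\gg_dk^{d-1}\epsilon^{-d}$.

*Proof.* Let $F$ be an elementary abelian group of order $q$, and let $F_0\le F$ have index $j$. In $F^d$, put $H_0=\{x:x_1\in F_0\}$, and $H_i=\{x:x_i=0\}$ for $1\le i\le d$. Note that $H_1\subseteq H_0$. Let $e_0,\dots,e_d$ be a basis of $\mathbb F_3^{d+1}$, and set
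$$G=F^d\times\mathbb F_3^{d+1},\qquad A=\bigcup_{i=0}^dH_i\times\{e_i\}.$$
Then $|A|=q^d/j+dq^{d-1}$ and $|A-A|\le(d+1)^2q^d\le k|A|$.

Call $F^d\times\{e_i\}$ the $i$-th *layer*. The nonzero differences $e_i-e_l$ are distinct. So a translate $A+(a,s)$ with $s\ne0$ meets at most one layer.

Suppose that a set $Y$ of size $d+1\ge3$ is shattered by translates of $A$. After translating, we may assume $Y\subseteq A$. There are three cases.

- *$Y$ lies in one layer.* The $d+1$ sets $Y\setminus\{y\}$ pairwise intersect and are incomparable. They must therefore be cut out by cosets of $d+1$ pairwise incomparable subgroups $H_i$. This is impossible, since $H_1\subseteq H_0$.
- *$Y$ has two points $y,y'$ in one layer, and a point $y''$ in another.* Any translate containing $y$ and $y''$ has $s=0$, and so contains $y'$.
- *$Y$ has one point in each layer.* Any translate containing the points in layers 1 and 2 has $s=0$ and $a\in H_1$. It therefore contains the point in layer 0.

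Each case contradicts shattering, so the VC-dimension is at most $d$.

Every $g\ne0$ moves some $H_i\times\{e_i\}$ entirely off $A$. Hence $|(A+g)\triangle A|\ge q^{d-1}$. Put $\epsilon=q^{d-1}/(4|A|)\asymp_dj/q$.

Since $G$ is abelian of exponent 3, $P$ is a subgroup. If $|A\triangle(D+P)|\le\epsilon|A|$, then each $g\in P$ satisfies $|(A+g)\triangle A|\le q^{d-1}/2$. So $P=\{0\}$ and $|D|\ge|A|/2$. Finally,
$$|A|\ge j^{d-1}(q/j)^d\gg_dk^{d-1}\epsilon^{-d}.\qquad∎$$

**The rank.** Let $A$ be the set of points of $\mathbb Z^{d-1}$ in the Euclidean ball of radius $n$ about the origin. Its translates have VC-dimension at most $d$, and $k=O_d(1)$. A progression of rank at most $d-2$ lies in a hyperplane. If it is contained in $A-A$, it has $O_d(n^{d-2})=o(|A|)$ points as $n\to\infty$. So the rank bound in Theorem A cannot be lowered below $d-1$.
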